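\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\Ha}{\mathrm{Ha}}

\title[Threefolds of dense globally $F$-split type]{Threefolds of dense globally $F$-split type are of Calabi--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every normal complex projective threefold of dense globally $F$-split type is of Calabi--Yau type, which answers a question of Schwede and Smith in dimension three. The main step is a bound, independent of the characteristic, for complements on globally $F$-split threefolds.
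\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Varieties are normal and are defined over an algebraically closed field $k$, unless another field is named. Schwede and Smith (\cite[Theorem 4.3]{SS10}) showed that a globally $F$-split variety in characteristic $p$ carries a log canonical Calabi--Yau boundary. Their boundary has denominators that depend on $p$, so it gives no direct information about a variety in characteristic zero whose reductions are globally $F$-split. In this paper, we bound the denominators in dimension three (Theorem \ref{bounded}), and we use the bound to construct a boundary in characteristic zero (Theorem \ref{main}).

We first recall the terminology. A projective variety $X$ is of \emph{Calabi--Yau type} if there is an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta\sim_\Q 0$ and $(X,\Delta)$ is log canonical (\emph{lc} for short). Such a $\Delta$ is an \emph{$N$-complement} if $N(K_X+\Delta)\sim 0$. A variety in characteristic $p$ is \emph{globally $F$-split} if the Frobenius map $\OO_X\to F_*\OO_X$ splits. A complex variety is of \emph{dense globally $F$-split type} if it has a model over a finitely generated subring of $\mathbb C$ whose fibers over a dense set of closed points are globally $F$-split.

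\begin{question}[{\cite[Question 7.1]{SS10}}]\label{ssq}
Is every projective variety of dense globally $F$-split type of Calabi--Yau type?
\end{question}

The answer is affirmative for surfaces by Gongyo and Takagi (\cite{GT16}), and for $\Q$-factorial Mori dream spaces by Gongyo, Okawa, Sannai, and Takagi (\cite[Theorem 1.5]{GOST15}). We settle the three-dimensional case. No assumption is made on the singularities, and $K_X$ need not be $\Q$-Cartier.

\begin{theorem}\label{main}
Every normal complex projective threefold of dense globally $F$-split type is of Calabi--Yau type.
\end{theorem}

Schwede and Smith also asked whether globally $F$-regular type implies Fano type. This is known for surfaces (\cite{Oka17}, \cite{GT16}, \cite{HP15}), and we do not address it here.

Theorem \ref{main} is deduced from the following result in positive characteristic.

\begin{theorem}\label{bounded}
There are positive integers $N$ and $p_0$ such that every normal projective globally $F$-split threefold $X$ in characteristic $p>p_0$ satisfies one of the following.
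\begin{enumerate}
\item $X$ has an $N$-complement.
\item There are a klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\Q0$ and a birational contraction $X\dashrightarrow Y$ to a projective variety which contracts every component of $\Delta$.
\end{enumerate}
\end{theorem}

In the second case $\Delta$ is rigid, and we recover it in characteristic zero from the negative part of a Zariski decomposition.

In characteristic zero, complements are bounded for varieties of Fano type by Birkar (\cite{Bir19}), and for threefolds of Calabi--Yau type by Filipazzi, Moraga, and Xu (\cite{FMX19}). In large characteristic, they are bounded for threefolds of Fano type by Jiang (\cite{Jia25}, \cite{Jia26}), who credits Jihao Liu with several of the main results of \cite{Jia26}. For threefolds of Calabi--Yau type in characteristic $p$ there is no such bound, because of wild fibers (Example \ref{atiyah}).

As in \cite{PS09} and \cite{FMX19}, we look for a complement on the base of a Calabi--Yau fibration. The usual canonical bundle formula is not available. In its place, we construct a function on valuations which has bounded denominators and lies between the $F$-pure threshold and the log canonical threshold of the fibers, suitably normalized (Proposition \ref{weight}). The lower bound produces a complement on the base, and the upper bound shows that its pull-back is lc. Two of our inputs, \cite{BWX26} and \cite{Jia26}, are recent preprints. We state what we use from them in Subsection \ref{inputs}.

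Section \ref{setupsec} fixes notation and collects known results. In Section \ref{centersec}, we attach a fibration to a Frobenius splitting and describe its generic fiber. Section \ref{weightsec} contains the proof of Proposition \ref{weight}, and Section \ref{compsec} that of Theorem \ref{bounded}. In Section \ref{zerosec}, we prove Theorem \ref{main} and give an example.

\section{Basic setup}\label{setupsec}

In this section, we express complements and Frobenius splittings in terms of rational forms. Until Section \ref{zerosec}, the characteristic $p$ of $k$ is larger than $42$ and than finitely many other absolute constants. The word \emph{bounded} means bounded by an absolute constant.

\subsection{Forms and strata}

Let $L$ be a function field of dimension $n$ over $k$. An \emph{$m$-form} is a nonzero element $\Theta$ of $(\Omega^n_{L/k})^{\otimes m}$, and a \emph{top form} is the case $m=1$. For a model $Y$ of $L$ and a divisorial valuation $E$ of $L$, put
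\[
\Delta_\Theta=-\tfrac1m\dv_Y\Theta,\qquad A_\Theta(E)=1+\tfrac1m\ord_E\Theta .
\]
Thus $A_\Theta$ is the log discrepancy function of $(Y,\Delta_\Theta)$. An \emph{$m$-complement} of a pair $(Y,S)$ is an $m$-form $\Theta$ with $\Delta_\Theta\geq S$ and $A_\Theta\geq0$.

Let $E_1$ extend $E$ to a finite separable extension, with ramification index $e$ and different exponent $\delta$. Then
\begin{equation}\label{ram}
A_\Theta(E_1)=eA_\Theta(E)+\delta^{\log},\qquad \delta^{\log}:=\delta-e+1\geq0,
\end{equation}
and $\delta^{\log}=0$ if the extension is tame.

The \emph{strata} of a dlt pair $(Y,S)$ are $Y$ and its lc centers. If $Y$ is $\Q$-factorial of dimension at most three, then each stratum $V$ is normal, and adjunction gives a dlt pair $(V,S_V)$. This pair is klt exactly when $V$ is a minimal stratum. If $S$ is reduced, then $S_V$ has standard coefficients, that is, $1$ or $1-1/n$ (see \cite[Chapter 4]{Kol13}, \cite{Bir16}). Suppose that $\Delta_\Theta=S+P$ and that $V$ is not in the support of $P$. Then the iterated residue $\Res_V\Theta$ is an $m$-form on $V$, defined up to sign, whose associated divisor is $S_V+P|_V$.

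\subsection{Frobenius splittings}

Let $C$ be the Cartier operator on top forms, and let $q=p^e$. A $(q-1)$-form $\Phi$ defines an additive map $\phi\colon L\to L$ with $\phi(b^qa)=b\phi(a)$ by
\[
\phi(a)\,\omega=C^e(a\,\omega^q/\Phi),
\]
where $\omega$ is any top form. Every nonzero map of this kind comes from a unique $\Phi$. A variety $X$ is globally $F$-split if and only if there is a $(p-1)$-form $\Phi$ with $\Delta_\Phi\geq0$ on $X$ and $\phi(1)=1$ (see \cite[Section 1.3]{BrK05}). The following facts are standard.

\begin{lemma}\label{frob}
Let $E$ be a divisorial valuation of $L$.
\begin{enumerate}
\item We have $q\ord_E\phi(a)\geq\ord_Ea-(q-1)A_\Phi(E)$, with equality for some $a\neq0$. In particular, $A_\Phi\geq0$ if $\phi(1)\in k^*$.
\item Suppose that $\Delta_\Phi\geq0$ on $Y$, and let $B$ be an integral divisor. If $\dv a\geq qB$, then $\dv\phi(a)\geq B$.
\item If $A_\Phi(E)=0$, then $\phi$ preserves the valuation ring of $E$ and its maximal ideal. The induced map on the residue field is the one attached to $\Res_E\Phi$.
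\end{enumerate}
\end{lemma}

\begin{proof}
Choose a uniformizer $t$ and units $y_i$ such that $\omega=d\log t\wedge\bigwedge_i d\log y_i$ has a simple pole along $E$. Then $C(\omega)=\omega$ and $C(t^j\OO_E\,\omega)\subset t^{\lceil j/p\rceil}\OO_E\,\omega$. This gives (1), with equality for $a=\Phi/\omega^{q-1}$. The rest follows from (1) and the compatibility of $C$ with residues.
\end{proof}

\subsection{Threefolds in positive characteristic}\label{inputs}

We freely use log resolutions, $\Q$-factorial dlt modifications, and the minimal model program (MMP) for threefolds (\cite{Bir16}, \cite{HNT20}). We also need the next three theorems.

\begin{theorem}[{\cite[Theorem 1.1]{BWX26}}]\label{abundance}
If $(Y,B)$ is a projective lc threefold pair in characteristic $p>42$ and $K_Y+B$ is nef, then $K_Y+B$ is semiample.
\end{theorem}

For a finite set $R\subset[0,1]\cap\Q$, let $\mathcal H(R)=\{0,1\}\cup\{1-r/e: r\in R,\ e\in\Z_{>0}\}$.

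\begin{theorem}[{\cite[Theorems 1.1 and 3.5]{Jia26}}]\label{jiang}
\leavevmode
\begin{enumerate}
\item There are integers $n(R)$ and $p(R)$ with the following property. Let $(Y,B)$ be a projective lc threefold pair in characteristic $p>p(R)$. If $Y$ is of Fano type, $-(K_Y+B)$ is nef, and the coefficients of $B$ lie in $\mathcal H(R)$, then $(Y,B)$ has an $n(R)$-complement.
\item There are integers $n_0$ and $p_1$ such that $n_0(K_T+B)\sim0$ for every projective lc surface pair $(T,B)$ in characteristic $p>p_1$ with standard coefficients and $K_T+B\equiv0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2, Corollaries 1.6 and 1.7]{FW20}}]\label{fw}
Let $(Y,B)$ be a pair of dimension at most three in characteristic $p>5$. Let $g\colon Y\to Z$ be a contraction such that $-(K_Y+B)$ is $g$-nef, and let $z\in Z$ be a point, not necessarily closed.
\begin{enumerate}
\item If the non-klt locus meets $g^{-1}(z)$ in a disconnected set, then this set has two components and $(Y,B)$ is lc near $g^{-1}(z)$.
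\item If $(Y,B)$ is dlt, then the lc centers which are minimal among those whose image contains $z$ are $\PP^1$-linked over $Z$.
\item If $(Y,B)$ is lc, then among the images of lc centers that contain $z$, if any, there is a unique smallest one, and it is unibranch at $z$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{link}
Suppose that $B=\Delta_\Theta$ in (2). A direct link is a stratum which is birational over $Z$ to a $\PP^1$-bundle whose horizontal boundary consists of the two linked centers. In a suitable fiber coordinate $t$, the residue of $\Theta$ on this stratum is $(dt/t)^m$ times a form on the base. Hence linked centers are birational over $Z$ by a map which identifies the residues of $\Theta$ up to sign (cf.\ \cite[Sections 4.4 and 4.5]{Kol13}).
\end{remark}

\begin{lemma}\label{image}
Let $(Y,B)$ be a projective $\Q$-factorial dlt pair of dimension at most three. Suppose that $-(K_Y+B)\sim_\Q g^*H$, where $g\colon Y\to Z$ is a morphism to a projective variety and $H$ is ample. Then all minimal strata have the same image in $Z$.
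\end{lemma}

\begin{proof}
By induction on the dimension, the minimal strata in a given component of $\lfloor B\rfloor$ have the same image. Two components which meet share a minimal stratum, so we may assume that $\lfloor B\rfloor$ is disconnected. We claim that every stratum $V$ then maps onto $g(Y)$. If not, choose $0\leq H'\sim_\Q H$ containing $g(V)$ but not $g(Y)$. For small $\epsilon>0$, the pair $(Y,B+\epsilon g^*H')$ is not lc and its non-klt locus is $\lfloor B\rfloor$. This contradicts Theorem \ref{fw} (1), applied over a point.
\end{proof}

A statement similar to the next one appears in \cite[Section 2]{BWX26}.

\begin{lemma}\label{cartier}
Let $(Y,E)$ be a projective $\Q$-factorial dlt threefold pair such that $E$ is reduced and $(K_Y+E)|_E\equiv0$. Then $n_0(K_Y+E)$ is Cartier near $E$.
\end{lemma}

\begin{proof}
Let $T$ be a component of $E$, and put $P=n_0(K_Y+E)$. By Theorem \ref{jiang} (2), we have $n_0(K_T+E_T)\sim0$. Consider a curve in $T$. If its coefficient in $E_T$ is $1$, then $Y$ is smooth at its generic point. If the coefficient is $1-1/n$, then $n$ divides $n_0$, and $n$ times any Weil divisor is Cartier there (\cite[3.35]{Kol13}). So $P$ is Cartier at the generic point of every curve in $T$.

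Since $(Y,T)$ is plt, the restriction $\OO_Y(P)\to\OO_T(P|_T)\simeq\OO_T$ is then surjective (\cite[Lemma 3.6]{Jia26}; this follows from the Cohen--Macaulay property of $\OO_Y(P-T)$, proved in \cite{BK23}). Lift a generator near a point $y\in T$. The divisor of the lift is effective and $\Q$-Cartier, and it contains no curve of $T$ through $y$. Hence it misses $y$.
\end{proof}

\section{Finding the minimal center}\label{centersec}

In this section, we construct the fibration on whose base we will look for a complement. From now on, $X$ is a projective globally $F$-split threefold. We fix a $(p-1)$-form $\Phi$ with $\Delta_\Phi\geq0$ on $X$ and $\phi(1)=1$.

\subsection{A semiample model}

\begin{lemma}\label{model}
There are a projective $\Q$-factorial model $Y$ of $k(X)$ and a contraction $g\colon Y\to Z$ with the following properties.
\begin{enumerate}
\item On $Y$, we have $\Delta_\Phi=S+g^*\Gamma$. Here $S$ is reduced, $(Y,S)$ is dlt, and $\Gamma$ is an effective ample $\Q$-Cartier divisor which contains the image of no stratum.
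\item Every $m$-complement of $(Y,S)$ is an $m$-complement of $X$.
\item If $S=0$ and $Z$ is a point, then Theorem \ref{bounded} (2) holds.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(X,\Delta_\Phi)$ is lc by Lemma \ref{frob}. Let $(X',S'+\Gamma')$ be a $\Q$-factorial dlt modification, where $S'$ is the reduced part of the boundary. For small $\epsilon>0$, the pair $(X',S'+(1+\epsilon)\Gamma')$ is dlt, and its log canonical divisor is $\Q$-linearly equivalent to $\epsilon\Gamma'$. Run its MMP, and let $Y$ be the output. Only components of $\Gamma'$ are contracted, and the transform of $\Gamma'$ is semiample by Theorem \ref{abundance}. Let $g$ be the associated contraction. Then (1) and (3) hold.

The MMP preserves the sections of all sufficiently divisible multiples of $\Gamma'$. Therefore $\Delta_\Theta\geq S$ on $Y$ implies $\Delta_\Theta\geq S'$ on $X'$, which gives (2).
\end{proof}

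We exclude the case in Lemma \ref{model} (3) until the end of Section \ref{compsec}. Fix a minimal stratum $V$ of $(Y,S)$ and put $W=g(V)$, so that $\dim V-\dim W\leq2$. By Lemma \ref{image}, the image of every stratum contains $W$. Let $\xi$ be the generic point of $W$, and let $K=k(W)$.

Let $I$ be the least positive integer such that $I(K_Y+S)\sim0$ over a neighborhood of $\xi$, and let $\Omega$ be an $I$-form with $\Delta_\Omega=S$ over such a neighborhood. Since $\xi\notin\Gamma$, the integer $I$ divides $p-1$. We can write $\Phi=\Omega^{(p-1)/I}/h$ with $h\in\OO_{Z,\xi}^*$. Put
\begin{equation}\label{defD}
D=\tfrac1{p-1}\dv h-\Gamma,\qquad\text{so that}\qquad \Delta_\Omega=S-g^*D .
\end{equation}
Then $-D$ is ample, $\xi$ is not in the support of $D$, and $Ig^*D$ is integral.

\subsection{The generic fiber}

Over a neighborhood of $\xi$, let $\widetilde Y\to Y$ be the cyclic cover on which $\Omega$ has an $I$-th root $\widetilde\Omega$. It is \'etale over the smooth locus of $Y$, so the preimage of $S$ is a dlt boundary. Let $\widetilde Y\to\widetilde Z\to Z$ be the Stein factorization. The algebra of $\widetilde Z$ over $\OO_{Z,\xi}$ is graded by $\Z/I$. By the minimality of $I$, it has no homogeneous unit of nonzero degree. Hence $\widetilde Z$ has exactly one point $\widetilde\xi$ over $\xi$, and its residue field is $K$.

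Let $\widetilde V$ be the normalization of a stratum over $V$. Put $L=k(\widetilde V)$ and $\rho=\Res_{\widetilde V}\widetilde\Omega$. The extension $L/k(V)$ is cyclic of degree prime to $p$. Define $\psi\colon L\to L$ by $\psi(a)\rho=C(a\rho)$. By Lemma \ref{frob} (3), the splitting $\phi$ induces the map $a\mapsto\psi(ha)$ on $k(V)$. Since $\phi$ preserves $g_*\OO_Y=\OO_Z$, we obtain
\begin{equation}\label{psi}
\psi(K)\subset K,\qquad \psi(h)=1 .
\end{equation}

\begin{lemma}
The extension $L/K$ is separable.
\end{lemma}

\begin{proof}
Let $a_i\in K$ be linearly independent over $K^p$, and suppose that $\sum a_if_i^p=0$ with $f_i\in L$. The pairing $(c,a)\mapsto\psi(ca)$ on $K$ is nondegenerate by \eqref{psi}. So for each $j$, there is $c\in K$ with $\psi(ca_i)=\delta_{ij}$. Then $f_j=\psi(c\sum a_if_i^p)=0$, and MacLane's criterion applies.
\end{proof}

Let $K'$ be the algebraic closure of $K$ in $L$. Fix a top form $\eta$ of $K$, and write $\rho=\omega\wedge\eta$ with a relative top form $\omega$. Over $\xi$, the divisor $\Delta_\rho$ on $\widetilde V$ is effective and integral, and $A_\rho>0$ because $V$ is minimal. Hence the generic fiber of $\widetilde V\to W$ has canonical singularities, and $\omega$ generates its dualizing sheaf. Let $G$ be its minimal resolution. It is a regular, projective, geometrically integral variety over $K'$ with $\omega_G=\OO_G\,\omega$.

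The trace of the relative Frobenius of $G$ sends $\omega$ to $\Ha\cdot\omega^{(p)}$, where $\Ha\in K'$ is the \emph{Hasse invariant}. It commutes with extensions of $K'$. By the transitivity of traces,
\begin{equation}\label{hasse}
C(a\,\omega\wedge\eta)=\omega\wedge C(a\,\Ha\,\eta)\qquad(a\in K').
\end{equation}
Thus $\psi|_{K'}$ is the map attached to $\eta^{p-1}/\Ha$. By \eqref{psi}, we have $\Ha\in K^*$.

\begin{lemma}\label{fiber}
One of the following holds.
\begin{enumerate}
\item $G$ is a torsor under an abelian variety of dimension $0$, $1$, or $2$.
\item $G$ is geometrically a K3 surface with Du Val singularities, and it has a zero-cycle whose degree is between $1$ and $24$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline G$ be the base change to an algebraic closure of $K'$. Since $\Ha\neq0$, the relative trace defines a Frobenius splitting $\overline\phi$ of $\overline G$, and $\overline\phi(\OO_G)\subset\OO_G\otimes K'^{1/p}$. On the normalization, the divisor of this splitting is the conductor. So the conductor is reduced by Lemma \ref{frob} (1). It is also divisible by $p-1$ (\cite[Theorems 1.1 and 1.2]{PW22}). Hence it vanishes, and $\overline G$ is normal. This settles the case $\dim G\leq1$.

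Let $\dim G=2$, and suppose that $y\in\overline G$ is neither smooth nor Du Val. Then $y$ is an lc center, so $\overline\phi(a)(y)=a(y)^{1/p}$ for all $a$ by Lemma \ref{frob} (3). The residue field $\kappa$ of $G$ at the image of $y$ therefore satisfies $\kappa^{1/p}\subset\kappa K'^{1/p}$. This means that $\kappa/K'$ is separable. A regular variety is smooth at a separable point, which is a contradiction.

The minimal resolution of $\overline G$ has trivial canonical bundle, so it is an abelian surface or a K3 surface. In the first case, $G$ is smooth and is a torsor under its Albanese variety. In the second case, if $G$ is smooth, then $c_2(G)$ has degree $24$. Otherwise, the length of the singular scheme of $G$ over $K'$ is the sum of the Tjurina numbers. As $p>42$, this sum is the number of exceptional curves, which is at most $21$.
\end{proof}

When $\dim G\leq1$, we attach a nonzero pair $(\alpha_0,\alpha_1)\in K'^2$ to $(G,\omega)$. If $\dim G=0$, then $\omega\in K'$, and we take $(\omega^{-12},0)$. If $\dim G=1$, we write the Jacobian as $y^2=x^3+ax+b$ with $\omega$ corresponding to $dx/y$, and we take $(a^3,b^2)$. The pair depends only on the isomorphism class of $(G,\omega)$. It is multiplied by $c^{-12}$ when $\omega$ is multiplied by $c$.

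The next proof follows the residue method of Fujino (\cite{Fuj01}) and Koll\'ar (\cite[Section 4.5]{Kol13}).

\begin{proposition}\label{index}
The integer $I$ is bounded. If $\dim G\leq1$, then $I$ divides $12$ and $\alpha_0,\alpha_1\in K$.
\end{proposition}

\begin{proof}
Let $\sigma$ generate the Galois group of $\widetilde Y\to Y$. It fixes $\widetilde\xi$ and multiplies $\widetilde\Omega$ by a primitive $I$-th root of unity $\zeta$. If $V=Y$, then $K'=K$ and $\sigma$ acts on $G$.

Suppose that $\dim G\leq1$. If $V=Y$, then $(G,\omega)\simeq(G,\zeta\omega)$, so $\zeta^{12}=1$. If $V\neq Y$, let $K_1/K$ be a finite Galois extension containing $K'$, and pass to an \'etale neighborhood of $\widetilde\xi$ with residue field $K_1$. Consider the generic fibers of the minimal strata, with their residues. Among them we find all pairs $(G\otimes_\iota K_1,\zeta^i\iota(\omega))$, where $\iota\colon K'\to K_1$ is a $K$-embedding. By Theorem \ref{fw} (2) and Remark \ref{link}, these pairs are isomorphic up to the sign of the form. Thus $\zeta^{-12i}\iota(\alpha_0,\alpha_1)$ is independent of $i$ and $\iota$, which proves the second assertion.

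Suppose that $\dim G=2$. If $V\neq Y$, then $W$ is a point, and the stratum over $V$ is a connected component of the non-klt locus lying over $\widetilde\xi$. It is preserved by $\sigma^2$ by Theorem \ref{fw} (1). In either case, $\sigma^2$ induces an automorphism of finite order of a K3 surface or an abelian surface, and it multiplies $\omega$ by $\zeta^2$. On a K3 surface, its order is at most $66$ (\cite{Keu16}). On an abelian surface, the group generated by its linear part acts faithfully on the $3$-torsion. Hence $I$ is bounded.
\end{proof}

\begin{remark}\label{surfindex}
When $\xi$ is closed, the proof uses nothing about $\Phi$ except that $p\nmid I$. Applied to a dlt modification of a surface, it recovers a known fact: if an lc surface singularity is not klt and its index is prime to $p$, then the index divides $12$.
\end{remark}

\section{Weights of degenerate fibers}\label{weightsec}

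In this section, we assume that $\dim W\geq1$, and we study $\rho$ along the valuations of $K$. For a divisorial valuation $x\colon K^*\to\Z$, let $d(x)$ be the order of $D|_W$ along $x$, and put
\[
u(x)=A_\eta(x)-\frac{x(\Ha)}{p-1}.
\]
This is the log discrepancy of the form attached to $\psi|_K$, and it encodes the $F$-different of Das and Schwede (\cite{DS17}). A divisorial valuation $E$ of $L$ is either trivial on $K$, or restricts to $e_Ex$ for some such $x$ and some positive integer $e_E$. In the latter case, we say that $E$ lies \emph{over} $x$. Up to a shift, $A_\rho(E)/e_E$ is the weight function studied in \cite{MN15}.

\begin{proposition}\label{weight}
There is an absolute constant $N_0$, divisible by $12$ and by $I$, with the following property. There is a function $w$ on the divisorial valuations of $K$, with values in $\frac1{N_0}\Z$, such that
\[
d(x)\leq u(x)\leq w(x)\leq A_\rho(E)/e_E\qquad\text{for every $E$ over $x$.}
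\]
If $\dim G\leq1$, then we can take $w(x)=A_\eta(x)-\frac1{12}\min\{x(\alpha_0),x(\alpha_1)\}$.
\end{proposition}

We prove the proposition by treating the two cases of Lemma \ref{fiber} in turn. We begin with the inequalities that do not involve $w$.

\begin{lemma}\label{outer}
For every $E$ over $x$, we have $d(x)+x(\Gamma|_W)\leq u(x)\leq A_\rho(E)/e_E$.
\end{lemma}

\begin{proof}
Since $\psi(h)=1$, Lemma \ref{frob} (1) on $K$ gives $x(h)\leq(p-1)u(x)$. This is the first inequality, by \eqref{defD}. For the second, choose $a\in K^*$ with $p\,x(\psi(a))=x(a)-(p-1)u(x)$, and apply Lemma \ref{frob} (1) on $L$ to $a$ and $E$.
\end{proof}

The second inequality uses only \eqref{hasse}. So it also holds for the base change of $G$ to a finite separable extension of $K'$.

\subsection{$G$ is a torsor under an abelian variety}

Suppose that $E$ restricts to $e\,x'$ on $K'$, where $x'$ is a divisorial valuation. The number
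\[
b(E)=A_{\omega\wedge\eta}(E)-eA_\eta(x')
\]
does not change if $\eta$ is replaced by another top form of $K'$. The next lemma is a logarithmic version, for valuations, of Viehweg's base change inequality (\cite{Vie83}). It allows wild extensions.

\begin{lemma}\label{basechange}
Let $K_1/K'$ be a finite separable extension, and let $E_1$ extend $E$ to $LK_1$. Define $b(E_1)$ relative to $K_1$. Then $b(E_1)\leq e(E_1/E)\,b(E)$.
\end{lemma}

\begin{proof}
Let $x_1$ be the valuation of $K_1$ below $E_1$, and let $t$ be a uniformizer of $x'$. By \eqref{ram},
\[
b(E_1)-e(E_1/E)\,b(E)=\delta^{\log}(E_1/E)-e(E_1/x_1)\,\delta^{\log}(x_1/x').
\]
Let $\OO_1$ be the integral closure of $\OO_{x'}$ in $K_1$. The trace dual of $\OO_1$ commutes with the base change $\OO_{x'}\to\OO_E$, and the trace dual of $\OO_1\otimes\OO_E$ contains that of its normalization. Hence $\delta(E_1/E)\leq e(E_1/x_1)\,\delta(x_1/x')$. So the displayed difference is at most $\ord_{E_1}t$.

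Now adjoin $t^{1/\ell}$ to all four fields, where $p\nmid\ell$. These extensions are tame, so they only multiply $b$ by the ramification index. Applying the same bound to the new fields shows that the original difference is at most $\frac1\ell\ord_{E_1}t$. Let $\ell$ tend to infinity.
\end{proof}

\begin{lemma}\label{abelian}
Proposition \ref{weight} holds if $G$ is a torsor under an abelian variety $J$.
\end{lemma}

\begin{proof}
Regard $\omega$ as an invariant form on $J$. Given $x'$, choose a finite separable extension $K_1/K'$ and a valuation $x_1$ over $x'$ at which $J$ is semistable. Write $\omega=c\,\omega_{\mathcal N}$, where $\omega_{\mathcal N}$ generates the invariant top forms on the N\'eron model $\mathcal N$. The number $\lambda(x')=x_1(c)/e(x_1/x')$ is independent of the choices (\cite[Section 7.4]{BLR90}). We claim that
\begin{equation}\label{neron}
-\frac{x'(\Ha)}{p-1}\leq\lambda(x')\leq\frac{b(E)}{e}
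\end{equation}
whenever $E$ restricts to $e\,x'$.

Enlarge $K_1$ so that $G(K_1)\neq\emptyset$, and identify $G$ with $J$ over $K_1$. A component of the special fiber of $\mathcal N$ has multiplicity one, and the value of $b$ on it is $x_1(c)$. So the first inequality follows from Lemma \ref{outer} over $K_1$.

For the second, let $E_1$ extend $E$. We first arrange that $E_1$ has a center on $\mathcal N$. Let $\Lambda'\subset\Lambda$ be the inclusion of lattices given by the monodromy pairing. Over any extension of $\OO_{x_1}$ by a discrete valuation ring of ramification index $r$, the N\'eron model contains the base change of $\mathcal N$ as an open subgroup. Its group of geometric components is $\frac1r\Lambda/\Lambda'$, compatibly with further extensions (\cite[Expos\'e IX, 10.3.5 and 11.5]{SGA7}). The generic point of $J$ is a point of $J(LK_1)$. Its component at $E_1$ lies in $\frac1r\Lambda/\Lambda'$ with $r=e(E_1/x_1)$. Replace $K_1$ by a separable extension which is totally ramified of degree $r$ at $x_1$, and extend $E_1$ again. The component now comes from the new $\mathcal N$. Thus the generic point extends to a morphism $\Spec\OO_{E_1}\to\mathcal N$, as required.

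Choose a top form $\eta_1$ of $K_1$ with $A_{\eta_1}(x_1)=0$. The divisor associated with $\omega_{\mathcal N}\wedge\eta_1$ on $\mathcal N$ is the smooth special fiber, so this form has nonnegative log discrepancy at $E_1$. Hence $b(E_1)\geq\ord_{E_1}c$. Lemma \ref{basechange} now gives \eqref{neron}.

For $x'$ over $x$, put $w(x)=A_\eta(x)+\lambda(x')/e(x'/x)$. If $\dim G\leq1$, then
\[
\lambda(x')=-\tfrac1{12}\min\{x'(\alpha_0),x'(\alpha_1)\}.
\]
This is clear in dimension zero. In dimension one, it holds because in a semistable minimal Weierstrass equation, $a$ and $b$ are integral and one of them is a unit. By Proposition \ref{index}, $w(x)$ is then independent of $x'$ and has the stated form. If $\dim G=2$, then $V=Y$ and $K'=K$. Since $J$ is semistable over $K(J[3])$ (\cite[Expos\'e IX, 4.7]{SGA7}), the denominator of $w(x)$ divides $|\mathrm{GL}_4(\mathbb F_3)|$.

Finally, $A_\eta(x')\geq e(x'/x)A_\eta(x)$ by \eqref{ram}. So \eqref{neron} gives $u(x)\leq w(x)\leq A_\rho(E)/e_E$.
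\end{proof}

\subsection{$G$ is a K3 surface}

\begin{lemma}\label{k3}
Proposition \ref{weight} holds in the case of Lemma \ref{fiber} (2).
\end{lemma}

\begin{proof}
Here $V=Y$, $K'=K$, and $x$ is a point of the smooth curve $Z=W$. Take a smooth projective model of $L$ over $Z$ whose reduced fiber over $x$ has simple normal crossings. Run the MMP over $Z$ with this reduced fiber as boundary. We obtain a $\Q$-factorial dlt pair $(Y_1,B_1)$ with a morphism $f\colon Y_1\to Z$ such that $K_{Y_1}+B_1$ is $f$-nef.

The generic fiber of $f$ is a minimal regular model of $G$, so it is $G$. Thus $\dv\rho+B_1$ is vertical. Being $f$-nef, it equals $w(x)f^*x$ near $B_1$ for some rational number $w(x)$. Since the pair is lc, we have $A_\rho(E)\geq e_Ew(x)$ for every $E$ over $x$. Equality holds for the components of $B_1$, so $u(x)\leq w(x)$ by Lemma \ref{outer}.

By Lemma \ref{cartier}, the divisor $n_0w(x)f^*x$ is Cartier. Let $s\leq24$ be the degree of the zero-cycle in Lemma \ref{fiber}. Intersecting this divisor with the closure of the zero-cycle gives $sn_0w(x)\in\Z$.
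\end{proof}

\begin{proof}[Proof of Proposition \ref{weight}]
Combine Proposition \ref{index} with Lemmas \ref{fiber}, \ref{outer}, \ref{abelian}, and \ref{k3}.
\end{proof}

\section{Existence of complements}\label{compsec}

In this section, we construct a complement of $(Y,S)$ from a rational function on $W$, and we finish with the proof of Theorem \ref{bounded}. Let $T$ be the normalization of $W$. Put
\[
\beta(x)=1+d(x)-w(x)\leq1,\qquad N_1=N_0!,\qquad R=\tfrac1{N_1}\Z\cap[0,1].
\]

\begin{lemma}\label{coeff}
If $x$ is a prime divisor on $T$, then $\beta(x)\in\mathcal H(R)$.
\end{lemma}

\begin{proof}
Let $P$ be a prime divisor on $V$ dominating $x$, with multiplicity $e$ over $x$ and with coefficient $1-1/n$ in $S_V$. For the $I$-form $\theta=\Res_V\Omega$, formula \eqref{defD} gives $A_\theta(P)=1/n+e\,d(x)$. As $L/k(V)$ is tame, Proposition \ref{weight} gives $A_\theta(P)-e\,w(x)=j/N_0$ for some integer $j\geq0$. Therefore
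\[
0\leq 1-\beta(x)=\frac1e\Big(\frac1n-\frac j{N_0}\Big).
\]
If $j=0$, then $\beta(x)=1-1/(en)$. If $j>0$, then $n\leq N_0$, so the number in parentheses lies in $R$.
\end{proof}

\begin{proposition}\label{lift}
Assume that $W=Z$ or $\dim W\leq1$. Let $m$ be a positive multiple of $I$. Suppose that there is $a\in K^*$ with
\begin{equation}\label{between}
m\,d(x)\leq x(a)\leq m\,w(x)
\end{equation}
for every divisorial valuation $x$ of $K$. Then $(Y,S)$ has an $m$-complement.
\end{proposition}

\begin{proof}
\emph{Step 1: lifting a power of $a$.} We show that for some $q=p^e$, there is $b\in\OO_{Z,\xi}$ with $b|_W=a^q$ and $\dv b\geq qmD$. This is clear if $W=Z$, and it follows from the ampleness of $-D$ if $W$ is a point. Assume that $W\neq Z$ is a curve. Restriction defines a finite morphism
\[
\Spec\bigoplus_{n\geq0}H^0(T,-nID|_T)\longrightarrow\Spec\bigoplus_{n\geq0}H^0(Z,-nID).
\]
It suffices to show that it is injective on closed points, since it is then a universal homeomorphism onto its image.

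The map $T\to W$ is injective by Theorem \ref{fw} (3). Let $y\in T$ map to $z\in W$. Let $r$ be the Cartier index of $ID$ at $z$, and let $r'$ be that of $ID|_T$ at $y$. Over $z$, our morphism is $\mathbb G_m/\mu_{r'}\to\mathbb G_m/\mu_r$. So we must show that $r/r'$ is a power of $p$.

Suppose that a prime $\ell\neq p$ divides $r/r'$. Near $z$, write $rID=\dv s$. Let $Y^\sharp\to Z^\sharp$ be the contraction obtained by adjoining $s^{1/\ell}$ and normalizing. Since $Ig^*D$ is integral, $Y^\sharp\to Y$ is \'etale in codimension one. Thus the pull-back of $(Y,S)$ is lc, and the minimal images of its lc centers are the components of the preimage $W^\sharp$ of $W$. Since $(r/\ell)ID$ is not Cartier at $z$, the variety $Z^\sharp$ has a single point over $z$. Since $\ell$ divides $\ord_y(s|_T)$, the curve $W^\sharp$ has $\ell$ branches at this point. This contradicts Theorem \ref{fw} (3).

\emph{Step 2: lifting $a$.} Put $\widetilde a=\phi^e(b)\in\OO_{Z,\xi}$. Since $\phi$ induces a splitting of $K$, we have $\widetilde a|_W=a$. By Lemma \ref{frob} (2), we have $\dv_Y\widetilde a\geq mg^*D$. Hence the $m$-form $\Theta=\Omega^{m/I}/\widetilde a$ satisfies
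\[
\Delta_\Theta=S+g^*P,\qquad P=\tfrac1m\dv\widetilde a-D\geq0,\qquad \xi\notin P .
\]

\emph{Step 3: log canonicity.} The residue of $\Theta$ on $V$ pulls back to $\pm\rho^m/a$ on $L$. This form has positive log discrepancy along the valuations which are trivial on $K$. Along the others, its log discrepancy is nonnegative by \eqref{between} and Proposition \ref{weight}. Since $L/k(V)$ is tame, $(V,S_V+g^*P|_V)$ is lc.

Suppose that $(Y,S+g^*P)$ is not lc. Then $V\neq Y$. Let $c<1$ be the lc threshold of $g^*P$ with respect to $(Y,S)$. Take a $\Q$-factorial dlt modification of $(Y,S+cg^*P)$ which is an isomorphism at the generic point of $V$. One of its strata maps into the support of $P$. By Lemma \ref{image}, so do all of its minimal strata. However, $(V,S_V+cg^*P|_V)$ is klt, so the strict transform of $V$ is a minimal stratum. Its image $W$ is not contained in $P$, which is a contradiction.
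\end{proof}

\subsection{$W$ is a point or a curve}

\begin{lemma}\label{curve}
If $\dim W\leq1$, then $(Y,S)$ has a complement of bounded index.
\end{lemma}

\begin{proof}
If $W$ is a point, apply Proposition \ref{lift} with $m=I$ and $a=1$.

Let $W$ be a curve. For almost all $x\in T$, we have $d(x)=0$ and $u(x)=1$, and hence $w(x)=1$ by Lemma \ref{coeff}. Let $\gamma$ be the genus of $T$, so that $\sum_x(u(x)-1)=2\gamma-2$. Then $\mu=\sum_x(w(x)-u(x))$ is a nonnegative element of $\frac1{N_0}\Z$, and
\[
0>\deg D|_T=2\gamma-2+\mu+\sum_x\beta(x).
\]
Thus $T\simeq\PP^1$. We claim that $m=N_1\cdot(4N_1)!$ satisfies
\begin{equation}\label{round}
m\mu+\sum_x\lceil m\beta(x)\rceil\leq2m .
\end{equation}

Order the values of $\beta$ as $\beta_1\geq\beta_2\geq\cdots$. For $i\geq3$, we have $\beta_i<2/3$, so $2N_1\beta_i\in\Z$. Put $s=\mu+\sum_{i\geq3}\beta_i$. If $s=0$, then \eqref{round} holds because $\beta_1,\beta_2\leq1$. Otherwise $s\geq1/(2N_1)$, so $\beta_2<1-1/(4N_1)$ and $m\beta_2\in\Z$. Then $m\beta_1$ is smaller than the integer $m(2-s-\beta_2)$, and \eqref{round} follows.

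The integers $c(x)=\lceil m\,d(x)\rceil$ satisfy $c(x)\leq m\,w(x)$, and \eqref{round} says that $\sum c(x)\leq0$. Raise $c$ from $0$ to $1$ at general points until the sum is zero. A function $a$ with divisor $\sum c(x)x$ then satisfies \eqref{between}.
\end{proof}

\subsection{$W=Z$ is a surface}

Here $\dim G\leq1$, so $I$ divides $12$. Choose a resolution $\pi\colon Z'\to Z$ on which $j=[\alpha_0:\alpha_1]$ is a morphism to $\PP^1$. Summing over the prime divisors of $Z'$, put
\[
B'=\sum\beta(x)\,x,\qquad M'=-\tfrac1{12}\sum\min\{x(\alpha_0),x(\alpha_1)\}\,x .
\]
Then $12M'\sim j^*\OO(1)$, and $K_{Z'}+B'+M'=\pi^*D$ with $K_{Z'}=\dv\eta$. We may assume that $B'$ has simple normal crossing support. Let $B$ and $M$ be the push-forwards to $Z$. By Lemma \ref{coeff}, the coefficients of $B$ lie in $\mathcal H(R)$.

Using Mumford's numerical pull-back and numerical log discrepancies $A_Z$, we have
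\begin{equation}\label{num}
0\leq w(x)-d(x)=A_Z(x)-x(\pi^*B)-x(\pi^*M-M')
\end{equation}
for each prime divisor $x$ on $Z'$. Both subtracted terms are nonnegative, the second by the negativity lemma.

\begin{lemma}\label{kltbase}
If $Z$ is klt, then $(Y,S)$ has a complement of bounded index.
\end{lemma}

\begin{proof}
By \eqref{num}, the pair $(Z,B)$ is lc. Since $M$ is nef, $-(K_Z+B)=M-D$ is ample. Thus $Z$ is of Fano type, and so is $Z\times\PP^1$.

On $Z'\times\PP^1$, let $H_0$ be the graph of $j$, and let $H_1,\dots,H_{23}$ be general constant sections. Put
\[
\mathcal B'=B'\times\PP^1+\tfrac1{12}(H_0+\dots+H_{23}).
\]
At most two of the $H_i$ pass through any point, and each $B'\times\PP^1+H_i$ has simple normal crossing support and coefficients at most one. By convexity, $\mathcal B'$ has nonnegative log discrepancies. Moreover, $12(K_{Z'\times\PP^1}+\mathcal B'-\pi^*D\times\PP^1)$ is principal. So the push-forward $(Z\times\PP^1,\mathcal B)$ is an lc pair which satisfies the hypotheses of Theorem \ref{jiang} (1).

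We obtain an $m$-complement with $m=12n(R)$. The divisor that it adds to $\mathcal B$ has degree zero on the fibers over $Z$, so it is $P\times\PP^1$ for some $P\geq0$. Then $m(D+P)=\dv a$ for some $a\in K^*$. For each divisorial valuation $x$, the log discrepancy of $x\times\PP^1$ with respect to the complement is $w(x)-x(a)/m$. Hence $a$ satisfies \eqref{between}.
\end{proof}

\begin{lemma}\label{lcbase}
If $Z$ is not klt, then $(Y,S)$ has a $12$-complement.
\end{lemma}

\begin{proof}
There is a curve $x\subset Z'$ over a point $z\in Z$ with $A_Z(x)\leq0$. All terms in \eqref{num} vanish for this $x$. It follows that $z\notin B$ and that $M'=\pi^*M$ over $z$. Hence $j$ is constant on $\pi^{-1}(z)$, and $12M$ is Cartier at $z$.

Since $d(x)=u(x)=w(x)$, Lemma \ref{outer} gives $z\notin\Gamma$. So $(p-1)D=\dv h$ near $z$. Thus $K_Z=D-M$ has index prime to $p$ at $z$, and $12D$ is Cartier at $z$ by Remark \ref{surfindex}. Also, the form attached to $\phi|_K$ has log discrepancy $u(x)-x(h)/(p-1)=0$ along $x$. By Lemma \ref{frob} (3),
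\begin{equation}\label{eval}
\phi^e(c)(z)=c(z)^{1/p^e}\qquad(c\in\OO_{Z,z}).
\end{equation}

For large $q=p^e$, choose $b$ with $\dv b\geq12qD$ and with equality near $z$. By Lemma \ref{frob} (2) and \eqref{eval}, the function $a=\phi^e(b)$ satisfies $\dv a\geq12D$, with equality near $z$. Then $\Theta=\Omega^{12/I}/a$ satisfies $\Delta_\Theta\geq S$.

The map attached to $\Theta^{(p^2-1)/12}$ is $y\mapsto\phi^2(cy)$, where $c=a^{(p^2-1)/12}h^{-(p+1)}$ is a unit at $z$. Its value at $1$ is a regular function on $Y$, hence a constant. This constant is nonzero by \eqref{eval}. So $A_\Theta\geq0$ by Lemma \ref{frob} (1).
\end{proof}

\subsection{$Z$ is a threefold and $\dim W\geq2$}

\begin{lemma}\label{big}
In this case, $(Y,S)$ has a complement of bounded index.
\end{lemma}

\begin{proof}
The morphism $g$ is birational. If $W=Z$, then $S=0$. If $W$ is a surface, then its strict transform $V$ is the only minimal stratum, so $S=V$ and $(Y,S)$ is plt. In both cases, $-(K_Y+S)$ is nef and is $\Q$-linearly equivalent to $H+P$, where $H$ is ample and $P\geq0$ contains no component of $S$. For $0<\epsilon'\ll\epsilon\ll1$, the pair $(Y,(1-\epsilon')S+\epsilon P)$ is klt and log Fano. Now apply Theorem \ref{jiang} (1) to $(Y,S)$.
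\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded}]
If $S=0$ and $Z$ is a point, then (2) holds by Lemma \ref{model}. Otherwise, Lemmas \ref{curve}, \ref{kltbase}, \ref{lcbase}, and \ref{big} cover all cases, and they give a complement of $(Y,S)$ of bounded index. It is a complement of $X$ by Lemma \ref{model}. Let $N$ be a common multiple of the possible indices.
\end{proof}

\section{Complements in characteristic zero}\label{zerosec}

In this section, we answer Question \ref{ssq} for threefolds. We then give an example which shows that the Frobenius splitting is needed in both main theorems.

\subsection{Threefolds of dense globally $F$-split type}

Let $X$ be a normal complex projective threefold. We write $X_s$ for the geometric fiber of a model over a closed point $s$. We enlarge and localize the base ring whenever finitely many further objects have to be spread out. This preserves the density of sets of closed points.

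\begin{lemma}\label{descend1}
Fix $N$. If $X_s$ has an $N$-complement for a dense set of $s$, then so does $X$.
\end{lemma}

\begin{proof}
For general $s$, the space $H^0(X_s,-NK_{X_s})$ is the reduction of $H^0(X,-NK_X)$. So the latter is nonzero. Regard its elements as rational sections of $-NK_{X'}$ on a resolution $X'$. We choose $X'$ so that their divisors are $NB+H$, where $H$ moves in a free linear system and $B$ is a fixed $\Q$-divisor with simple normal crossing support, not necessarily effective.

The same description holds on $X'_s$ for general $s$. The existence of an $N$-complement of $X_s$ shows that the coefficients of $B$ are at most one. By Bertini's theorem, $B+\frac1NH$ has nonnegative log discrepancies for general $H$. Its push-forward is an $N$-complement of $X$.
\end{proof}

For surfaces, the comparison of Zariski decompositions with their reductions was used in \cite{GT16}. We need such a comparison only when the positive part vanishes.

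\begin{lemma}\label{descend2}
If $X_s$ satisfies Theorem \ref{bounded} (2) for a dense set of $s$, then $X$ is of Calabi--Yau type.
\end{lemma}

\begin{proof}
Let $\pi\colon X'\to X$ be a resolution with exceptional divisors $E_i$. For $s$ in the dense set, let $\Theta_s$ be an $m_s$-form defining the given boundary, and let $\Delta'_s$ be its associated divisor on $X'_s$. For each $i$, choose a K\"ahler $3$-form $\omega_i$ on $X$ which is regular near the generic point of $\pi(E_i)$ and is generically nonzero. Then $\omega_i^{m_s}/\Theta_s$ is a regular function there. So the coefficient of $E_{i,s}$ in $\Delta'_s$ is at least $-\ord_{E_i}\omega_i$ for general $s$. Hence there is a fixed effective exceptional divisor $F$ with $\Delta'_s+F_s\geq0$.

Put $P=F-K_{X'}$, so that $P_s\sim_\Q\Delta'_s+F_s$. The divisor $P$ is pseudo-effective. Otherwise it would be negative on a covering family of curves (\cite{BDPP13}), and this family would spread out. The divisor $\Delta'_s+F_s$ is exceptional for the birational contraction $X'_s\dashrightarrow Y_s$. Thus $h^0(mP_s+H_s)$ is bounded as $m\to\infty$, for every multiple $H$ of a fixed ample divisor. By semicontinuity, the same holds on $X'$, that is, $\kappa_\sigma(P)=0$.

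It follows that $P$ is numerically equivalent to the negative part $Q$ of its divisorial Zariski decomposition (\cite[V.1.12]{Nak04}). The components of $Q$ are numerically independent (\cite[III.1.10]{Nak04}), so $Q$ is a $\Q$-divisor. Spread it out. An effective divisor which is numerically equivalent to an exceptional divisor is itself exceptional, and then the two are equal by the negativity lemma. Applying this on a common resolution of $X'_s$ and $Y_s$, we get $Q_s-F_s=\Delta'_s$. Therefore $(X',Q-F)$ has positive log discrepancies, as one sees by spreading out a log resolution.

On this log resolution $X''$, write the crepant pull-back of $Q-F$ as $B^+-B^-$, where $B^\pm\geq0$ have no common component. Then $(X'',B^+)$ is klt, $K_{X''}+B^+\equiv B^-$, and $B^-$ is exceptional over $X$. By abundance for klt pairs with $\kappa_\sigma=0$ (\cite[V.4.9]{Nak04}), the divisor $K_{X''}+B^+$ is $\Q$-linearly equivalent to an effective divisor, which must be $B^-$. Hence $K_X+\pi_*Q\sim_\Q0$, and $(X,\pi_*Q)$ is klt.
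\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The closed points of residue characteristic at most $p_0$ lie in a proper closed subset of the base. So one of the two alternatives of Theorem \ref{bounded} holds for a dense set of $s$. Apply Lemma \ref{descend1} or Lemma \ref{descend2}.
\end{proof}

\subsection{An example with a wild fiber}

The following classical surface shows that ``globally $F$-split'' cannot be weakened to ``of Calabi--Yau type'' in Theorem \ref{bounded}, or in the assumption on the reductions in Theorem \ref{main}.

\begin{example}\label{atiyah}
Let $\mathcal E$ be the nonsplit extension of $\OO_C$ by $\OO_C$ on an elliptic curve $C$ over $\Q$ (\cite{Ati57}). Let $\Sigma=\PP(\mathcal E)$, and let $C_0$ be the section with $-K_\Sigma\sim2C_0$. The bundle $\operatorname{Sym}^m\mathcal E$ is indecomposable in characteristic zero, and also in characteristic $p>m$. In these cases $h^0(mC_0)=1$. Hence $X=\Sigma\times\PP^1$ is not of Calabi--Yau type, and its reduction modulo $p$ has no $N$-complement with $2N<p$.

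At a large ordinary prime, $\Sigma$ becomes $(C'\times\PP^1)/(\Z/p)$, where the group acts by translations on both factors. The second projection induces an elliptic fibration with the multiple fiber $pC_0$. If $F_1$ and $F_2$ are smooth fibers, then $\frac1p(F_1+F_2)$ is a klt Calabi--Yau boundary on the reduction of $\Sigma$. So infinitely many reductions of $X$ are of Calabi--Yau type.

Take $\omega$ to be the pull-back of a regular form on $C$, and take $\eta$ with a simple pole at the image $x$ of $C_0$. Then $d(x)=1-2/p$ and $u(x)=w(x)=0$. Thus the inequality which fails without a splitting is the first one in Proposition \ref{weight}.
\end{example}

\end{document}
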